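# A short proof of the Banach fixed point theorem for higher rank groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bader, Furman, Gelander and Monod proved that higher rank groups and their lattices have the fixed point property on $L^p$-spaces and on many of their subspaces and quotients. We give a short proof that treats all local fields and all uniformly convex spaces at once, and does not assume property (T). An action without a fixed point yields a nonzero harmonic cocycle. The coefficients of this cocycle are Poisson integrals over two different partial flag varieties, which forces them to vanish.

## 1. Introduction

Banach spaces are real, and actions and representations are continuous. A *higher rank group* is a finite product $G=\prod_i\mathbf G_i(k_i)$, where $k_i$ is a local field of any characteristic and $\mathbf G_i$ is a connected almost $k_i$-simple group of $k_i$-rank at least $2$.

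**Theorem 1.** *Every affine isometric action of a higher rank group, or of a lattice in such a group, on a uniformly convex Banach space has a fixed point.*

Closed subspaces and quotients of $L^p$, $1<p<\infty$, are uniformly convex. So Theorem 1 contains Theorem B of [BFGM], which we take to be the main theorem of that paper, with no exponents excluded. Section 6, which is independent of the rest, gives a short proof of their Theorem A. We do not treat their Theorems C and D on products of arbitrary groups.

### Previous proofs

The proof in [BFGM] finds a subgroup isogenous to $\mathrm{SL}_3$ or $\mathrm{Sp}_4$. It invokes strong relative property (T) for $\mathrm{SL}_2\ltimes k^2$ and $\mathrm{SL}_2\ltimes \mathrm{Sym}^2(k^2)$, and transfers this to $L^p$ by the Banach–Lamperti theorem, the Mazur map and Hardin's extension theorem. It concludes with a Banach space Howe–Moore theorem and a commutation argument. In characteristic zero, [BBBS] extends the vanishing of cohomology with $L^p$ coefficients to higher degrees, using the opposition complex.

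The uniformly convex case was conjectured in [BFGM]. Lafforgue [La] and Liao [Li] proved it over non-Archimedean fields, through strong Banach property (T). Oppenheim [O1] proved it for a large family of real groups, including $\mathrm{SL}_n(\mathbb R)$ for $n\ge4$. De Laat and de la Salle [LS] completed the proof. These arguments rest on separate quantitative estimates for $\mathrm{SL}_3$ and $\mathrm{Sp}_4$, and they differ for the two kinds of field.

### What is new

The statement of Theorem 1 is known; the contribution is the proof. Its core, Sections 3 and 4, is a single qualitative argument with no case distinctions. It uses no form of property (T), no rank two subgroups, no Howe–Moore theorem and no structure theory of $L^p$. For Hilbert spaces it therefore also reproves Kazhdan's theorem.

The inputs are the textbook facts listed in Section 2, an ultrapower, the mean ergodic theorem and the Peter–Weyl theorem. The passage to lattices is the usual induction. As in the earlier proofs, non-uniform lattices require the undistortion theorem of [LMR].

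### Sources of ideas

Producing harmonic cocycles as rescaled limits goes back to Mok [Mo], Korevaar–Schoen [KS] and Shalom [Sh]. See [Oz] for a spectral proof and [LP, O2] for Banach space versions. Gelfand pairs are used to strengthen harmonicity in [BHV, Ch. 3] and, under a spectral gap assumption, in [BG]. The Poisson transform is Furstenberg's [Fu]. The use of singular directions is in the spirit of Casselman's proof of Garland's vanishing theorem; see [BW].

## 2. Standard facts

Until Section 5, assume that the $\mathbf G_i$ are simply connected. The group $G$ is compactly generated. For $a\in G$ put
$$U(a)=\{u\in G: a^{-n}ua^n\to e\}.$$
There are a compact subgroup $K$, closed subgroups $P\subset Q_1\cap Q_2$ and $Q_1,Q_2$, and elements $a_0,a_1,a_2$ with the following properties.

* **(G1)** $G=KP$, and compactly supported $K$-bi-invariant measures on $G$ commute under convolution.
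* **(G2)** $a_0^nkP\to P$ in $G/P$ for almost every $k\in K$.
* **(G3)** For $j=1,2$, the maps $q\mapsto a_j^{-n}qa_j^n$ converge uniformly on compact subsets of $Q_j$, and $U(a_j)\cup U(a_j^{-1})$ generates $G$.
* **(G4)** $Q_1\cup Q_2$ generates $G$.

For $\mathrm{SL}_3(\mathbb R)$, take $K=\mathrm{SO}(3)$, let $Q_1$ and $Q_2$ be the stabilizers of $\langle e_1\rangle$ and $\langle e_1,e_2\rangle$, and let $P=Q_1\cap Q_2$. Take $a_1=\operatorname{diag}(4,\frac12,\frac12)$, $a_2=\operatorname{diag}(2,2,\frac14)$ and $a_0=a_1a_2$.

In general, the four properties pass to products, so consider one factor. Let $P=Q_0$ be a minimal parabolic subgroup. Let $K$ be a maximal compact subgroup, chosen special if the field is non-Archimedean. Then (G1) consists of the Iwasawa decomposition and the Gelfand pair property; see [He, Ch. IV] and [Ca, §§3–4].

Since the rank is at least $2$, there are two distinct maximal proper parabolic subgroups $Q_1,Q_2$ containing $P$. Every subgroup containing $P$ is parabolic, so (G4) holds. This is the only use of higher rank.

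For $j=0,1,2$, write $Q_j=L_j\ltimes U_j$, and let $U_j^-$ be the opposite unipotent radical. Choose $a_j$ in the split centre of $L_j$ with $|\alpha(a_j)|>1$ for all roots $\alpha$ of $U_j$. Conjugation by $a_j^{-1}$ fixes $L_j$ pointwise and contracts $U_j$, while conjugation by $a_j$ contracts $U_j^-$. The groups $U_j$ and $U_j^-$ generate $G$ [Ma, I.1.5.4 and I.2.3.1], which gives (G3). Property (G2) holds because the big cell $U_0^-P/P$ has full measure in $G/P$.

**Lemma 2 (Mautner's argument).** *In an isometric representation $\rho$ of $G$, a vector fixed by $a_1$ or by $a_2$ is fixed by $G$. Every continuous homomorphism $c$ from $G$ to a Banach space is zero.*

*Proof.* Fix $j\in\{1,2\}$, and let $a=a_j^{\pm1}$ and $u\in U(a)$. If $\rho(a)x=x$, then
$$\|\rho(u)x-x\|=\|\rho(a^{-n}ua^n)x-x\|\to0.$$
Likewise $c(u)=c(a^{-n}ua^n)\to0$. By (G3), these elements $u$ generate $G$. ∎

**Notation.** We write an affine isometric action on $E$ as $g\cdot x=\rho(g)x+b(g)$. Here $b$ is a *cocycle*: a continuous map with $b(gh)=b(g)+\rho(g)b(h)$. The action has a fixed point exactly when $b$ is a *coboundary*, meaning $b(g)=v-\rho(g)v$ for some $v$. We write $E^G$ for the space of $\rho$-invariant vectors. For a compactly supported probability measure $\sigma$ on $G$, put $\sigma\cdot x=\int g\cdot x\,d\sigma(g)$.

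Let $dk$ be the Haar probability measure of $K$. Call $b$ *harmonic* if
$$b|_K=0\qquad\text{and}\qquad\int_Kb(kg)\,dk=0\quad\text{for all }g\in G.$$

## 3. An action without a fixed point yields a harmonic cocycle

**Proposition 3.** *Suppose $G$ acts by affine isometries on a uniformly convex space $E$ without a fixed point. Then there is a nonzero harmonic cocycle for an isometric representation on a uniformly convex space $F$ with $F^G=0$.*

*Proof.* Let $\rho$ be the linear part of the action. Fix a probability measure $\mu=m(g)\,dg$, where $m$ is continuous and $K$-bi-invariant, and its support $S$ is a compact symmetric generating neighbourhood of $e$.

Let $Z$ be the space of $\rho$-cocycles vanishing on $K$, with norm $\|b\|=\max_{s\in S}\|b(s)\|$. Since $\|b(g)\|\le n\|b\|$ for $g\in S^n$, this is a Banach space. Averaging over $K$ gives a $K$-fixed point of the action. Taking it as the origin, we see that $Z$ contains a cocycle that is not a coboundary.

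*Step 1: an approximate eigenvector.* For $b\in Z$, let $Ab\in Z$ be the cocycle obtained by moving the origin to the $K$-fixed point $v=\mu\cdot0=\int b\,d\mu$:
$$Ab(g)=g\cdot v-v=b(g)+\rho(g)v-v=\int_G b(h)\big(m(g^{-1}h)-m(h)\big)\,dh.\tag{1}$$
The operator $A$ is linear. Its $n$-th power moves the origin to $\mu^{*n}\cdot0$, which has norm at most $n\|b\|$. Hence $\|A^n\|\le1+2n$, and $1-tA$ is invertible for $0<t<1$.

The range of $1-A$ consists of coboundaries, so $1-A$ is not invertible. Therefore $\|(1-tA)^{-1}\|$ is unbounded as $t\to1$. This gives unit vectors $c_n\in Z$ with $\|Ac_n-c_n\|\to0$.

Put $b_n=Ac_n$. Then $\|b_n\|\to1$ and $\|Ab_n-b_n\|\to0$. The $b_n$ are equicontinuous, because for $g\in G$ and $s\in S$ formula (1) gives
$$\|b_n(gs)-b_n(g)\|=\|b_n(s)\|\le2\int_G|m(s^{-1}h)-m(h)|\,dh.$$

*Step 2: a limit.* The ultrapower of $E$ along a free ultrafilter on $\mathbb N$ is uniformly convex, and each $\rho(g)$ acts on it coordinatewise. The formula $b(g)=(b_n(g))_n$ defines a continuous cocycle vanishing on $K$. Let $F_0$ be the closed span of $b(G)$. The identity $\rho(g)b(h)=b(gh)-b(g)$ shows that $F_0$ is invariant and that the representation on it is continuous.

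By equicontinuity, maxima and integrals of the $b_n$ over compact sets are approximated by finite maxima and finite sums, uniformly in $n$. They therefore commute with the ultralimit, so $\|b\|=1$ and $Ab=b$. By (1), the latter says that $\int b\,d\mu\in F_0^G$.

Let $F=F_0/F_0^G$, which is uniformly convex. A cocycle with values in $F_0^G$ is a homomorphism, so it vanishes by Lemma 2. It follows that $b$ remains nonzero in $F$. The same remark, applied to coboundaries, shows that $F^G=0$. From now on we work in $F$, where $\mu\cdot0=0$.

*Step 3: harmonicity.* Fix $g\in G$. Let $\sigma$ be the $K$-bi-invariant probability measure on $KgK$, and put $w=\sigma\cdot0=\int_Kb(kg)\,dk$. By (G1),
$$\int\rho(h)w\,d\mu(h)=\mu\cdot(\sigma\cdot0)=\sigma\cdot(\mu\cdot0)=w.$$
Thus $w$ is an average of the vectors $\rho(h)w$, all of norm $\|w\|$. Strict convexity gives $\rho(h)w=w$ for all $h\in S$. Hence $w\in F^G=0$. ∎

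## 4. Harmonic cocycles vanish

The *Poisson transform* of $\varphi\in C(G/P)$ is the function
$$\mathcal P\varphi(g)=\int_K\varphi(gkP)\,dk.$$
By (G2) and dominated convergence, $\mathcal P\varphi(ga_0^n)\to\varphi(gP)$. So $\mathcal P$ is injective. We regard $C(G/Q_1)$ and $C(G/Q_2)$ as subspaces of $C(G/P)$. By (G4), their intersection consists of the constants.

**Proposition 4.** *Let $\rho$ be an isometric representation of $G$ on a reflexive space $F$ with $F^G=0$. Then every harmonic cocycle $b$ is zero.*

*Proof.* Let $C$ be the closed convex hull of the orbit $G\cdot0=b(G)$. Harmonicity says that $\int_Kk\cdot y\,dk=0$ for $y\in b(G)$, and hence for all $y\in C$. Applying $g$ gives
$$b(g)=\int_Kgk\cdot y\,dk\qquad(g\in G,\ y\in C).\tag{2}$$
Fix $j\in\{1,2\}$, and write $Q=Q_j$ and $a=a_j$.

*Step 1: $Q$ almost fixes points of $C$.* Put $y_N=\frac1N\sum_{n=1}^Nb(a^n)\in C$. For $q\in Q$, the cocycle identity gives
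$$q\cdot y_N-y_N=\frac1N\sum_{n=1}^N\rho(a)^n\,b(a^{-n}qa^n).$$
By (G3), $b(a^{-n}qa^n)$ converges to a continuous function of $q$, uniformly on compact sets. By Lemma 2, $\rho(a)$ fixes no nonzero vector. The mean ergodic theorem for reflexive spaces then says that $\frac1N\sum_{n=1}^N\rho(a)^n\to0$ strongly, hence uniformly on compact subsets of $F$. Therefore
$$\|q\cdot y_N-y_N\|\to0\quad\text{uniformly on compact subsets of }Q.\tag{3}$$

Replace $y_N$ by its average over the compact group $K\cap Q$. By (3), this changes $y_N$ by a vector tending to $0$. So (3) still holds, and now $y_N\in C$ is fixed by $K\cap Q$.

*Step 2: coefficients of $b$ are Poisson transforms from $G/Q$.* Let $\lambda\in F^*$ be *$K$-finite*, meaning that the functionals $\lambda\circ\rho(k)$, $k\in K$, span a finite-dimensional space. Since $G=KQ$ and $K\cap Q$ fixes $y_N$, the formula
$$\varphi_N(kQ)=\lambda(k\cdot y_N)=\lambda(\rho(k)y_N)\qquad(k\in K)$$
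defines a function $\varphi_N\in C(G/Q)$.

All the $\varphi_N$ lie in one finite-dimensional subspace $V\subset C(G/Q)$. Indeed, if we write $\lambda\circ\rho(k)=\sum_{i=1}^d\psi_i(k)\lambda_i$ in a basis, then each function $k\mapsto\varphi_N(kQ)$ is a linear combination of $\psi_1,\dots,\psi_d$.

Fix $g\in G$. For $k\in K$, write $gk=k'q$ with $k'\in K$ and $q\in Q$. Then $q$ lies in the compact set $Q\cap KgK$, and
$$|\lambda(gk\cdot y_N)-\varphi_N(gkQ)|=|\lambda(k'q\cdot y_N-k'\cdot y_N)|\le\|\lambda\|\,\|q\cdot y_N-y_N\|.$$
Integrating over $k$ and using (2) and (3), we get $\mathcal P\varphi_N(g)\to\lambda(b(g))$. The finite-dimensional space $\mathcal PV$ is closed under pointwise limits. Hence $\lambda\circ b\in\mathcal P\big(C(G/Q)\big)$.

*Step 3: compare the two parabolic subgroups.* Step 2 applies to both $Q_1$ and $Q_2$. Since $\mathcal P$ is injective, $\lambda\circ b$ is the Poisson transform of a function in $C(G/Q_1)\cap C(G/Q_2)$, that is, of a constant. As $b(e)=0$, we get $\lambda\circ b=0$.

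It remains to note that $K$-finite functionals separate points. Suppose $\lambda_0(y)\neq0$. By the Peter–Weyl theorem, some matrix coefficient $\psi$ of a finite-dimensional real representation of $K$ satisfies $\int_K\psi(k)\lambda_0(\rho(k)y)\,dk\ne0$. The functional $x\mapsto\int_K\psi(k)\lambda_0(\rho(k)x)\,dk$ is $K$-finite and does not vanish at $y$. Thus $b=0$. ∎

Uniformly convex spaces are reflexive. So Propositions 3 and 4 prove Theorem 1 for simply connected $G$.

## 5. Isogenies and lattices

Let $G$ now be any higher rank group. The image in $G$ of its simply connected form $\widetilde G$ is closed and cocompact [Ma, I.1.5.5 and I.2.3.1]. A point fixed by $\widetilde G$ therefore has a bounded $G$-orbit. In a uniformly convex space this orbit has a unique circumcentre, which $G$ fixes. This proves Theorem 1 for $G$.

Let $\Gamma<G$ be a lattice, acting by affine isometries on a uniformly convex space $E$. We induce the action, as in [Sh] and [BFGM]. Let $|\cdot|$ be the word length on $G$ for a compact symmetric generating neighbourhood of $e$. We use the following theorem, which is elementary for uniform lattices.

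> **Lubotzky–Mozes–Raghunathan** [LMR]. The lattice $\Gamma$ is finitely generated, and its word length is at most a constant times $|\cdot|$.

It is stated there for irreducible lattices. A general lattice is virtually a product of irreducible ones; see also [dlS, §5]. It gives a constant $L$ with $\|\gamma\cdot0\|\le L|\gamma|$ for all $\gamma\in\Gamma$.

On $X=G/\Gamma$, put $r(x)=\min\{|g|:g\Gamma=x\}$. We first show that $r\in L^2(X)$. Since $|r(g^{-1}x)-r(x)|\le|g|$, translation defines an isometric action of $G$ on the affine Hilbert space $r+L^2(X)$. The action is continuous, by continuity of translation in measure and dominated convergence. By Theorem 1 for $G$, it has a fixed point, which must be a constant function. So $r\in L^2(X)$.

Choose a Borel fundamental domain $\Omega\subset G$ with $|\omega|=r(\omega\Gamma)$ for $\omega\in\Omega$. Let $\mathcal E$ be the affine space of classes of measurable maps $f:G\to E$ such that
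$$f(h\gamma)=\gamma^{-1}\cdot f(h)\qquad\text{and}\qquad f|_\Omega\in L^2(\Omega;E).$$
Restriction identifies $\mathcal E$ with $L^2(\Omega;E)$, which is uniformly convex [Da]. For two equivariant maps $f,f'$, the function $\|f-f'\|$ descends to $X$, so left translation preserves their $L^2$ distance.

Let $f_0\in\mathcal E$ be the map vanishing on $\Omega$. If $g^{-1}\omega=\omega'\gamma$ with $\omega,\omega'\in\Omega$, then $|\omega'|\le|g|+|\omega|$, and so $|\gamma|\le2|g|+2|\omega|$. Hence
$$\|f_0(g^{-1}\omega)\|=\|\gamma^{-1}\cdot0\|\le2L\big(|g|+r(\omega\Gamma)\big).$$
The right side is square integrable, so $G$ acts on $\mathcal E$ by affine isometries. This action is continuous: its linear part is the usual induced representation, and the orbit map of $f_0$ is continuous by dominated convergence as above.

By Theorem 1 for $G$, there is a fixed $f\in\mathcal E$. It is almost everywhere constant, and equivariance shows that its value is fixed by $\Gamma$. This completes the proof of Theorem 1. ∎

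**Remark.** Conjecture 1.6 of [BFGM] allows affine actions with $D=\sup_g\|\rho(g)\|<\infty$. As observed there, this reduces to the isometric case. If the norm has modulus of convexity $\delta(\varepsilon)$, then the invariant norm $\sup_g\|\rho(g)x\|$ has modulus at least $\delta(\varepsilon/D)$.

## 6. A short proof of Theorem A

In this section $G$ is any locally compact second countable group. A sequence of unit vectors $x_n$ is *almost invariant* if $\rho(g)x_n-x_n\to0$ uniformly on compact sets. The group has property $(T_B)$ if, for every isometric representation on $B$, the quotient $B/B^G$ has no almost invariant sequence. All $L^p$-spaces are over $\sigma$-finite measures.

**Theorem 5** ([BFGM, Theorem A]). *If $G$ has property (T), then it has $(T_B)$ when $B$ is*

1. *an $L^p$-space with $1\le p<\infty$;*
2. *a closed subspace of one, with $1<p<\infty$ and $p\ne4,6,8,\dots$;*
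3. *a quotient of one, with $1<p<\infty$ and $p/(p-1)\ne4,6,8,\dots$.*

*Conversely, $(T_{L^p[0,1]})$ for some $1<p<\infty$ implies (T).*

As in [BFGM], we use the Mazur map $Mx=\operatorname{sgn}(x)|x|^{p/2}$. It restricts to a uniform homeomorphism between the unit spheres of $L^p$ and $L^2$ [BL, Theorem 9.1].

The next lemma replaces both the Banach–Lamperti theorem and Hardin's theorem. It is an elementary case of the Plotkin–Rudin equimeasurability principle; see [Ru]. Cheng [Ch] recently settled the excluded exponents, starting from a polynomial analogue of this identity.

**Lemma 6.** *Let $1\le p<\infty$ with $p\ne4,6,\dots$, and let $U$ be a linear isometry of a subspace $B\subset L^p$. Then $\langle MUx,MUy\rangle=\langle Mx,My\rangle$ for all $x,y\in B$.*

*Proof.* The case $p=2$ is clear, so assume $p\neq2$. Consider the continuous functions $\Phi$ on $\mathbb R^2$ with $\Phi(tz)=|t|^p\Phi(z)$ for all real $t$. Restriction to the unit circle identifies them with the continuous $\pi$-periodic functions of the angle $\theta$.

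Those $\Phi$ satisfying $\int\Phi(Ux,Uy)=\int\Phi(x,y)$ form a subspace that is closed in the supremum norm on the circle. It contains every function $(s,t)\mapsto|\alpha s+\beta t|^p$, and hence all translates of $|\cos\theta|^p$.

The Fourier coefficients $c_n=\int_{-\pi/2}^{\pi/2}\cos^p\theta\,\cos(2n\theta)\,d\theta$ satisfy
$$(p+2n+2)\,c_{n+1}=(p-2n)\,c_n,$$
as one sees by integrating the derivative of $\cos^{p+1}\theta\,\sin((2n+1)\theta)$. Since $c_0>0$ and $p$ is not an even integer, none of them vanishes. So the translates span a dense subspace, and the identity holds for all $\Phi$. Take $\Phi(s,t)=\operatorname{sgn}(st)|st|^{p/2}$. ∎

*Proof of Theorem 5.* First, $B/B^G$ has no almost invariant sequence if and only if
$$\operatorname{dist}(x_n,B^G)\to0\quad\text{for every almost invariant sequence }(x_n)\text{ in }B.\tag{4}$$
The forward implication is immediate. For the converse, let $z=\rho(g)x-x$ and $u\in B^G$. The Cesàro averages of $\rho(g)^n(z-u)$ tend to $-u$, so $\|u\|\le\|z-u\|$. Hence $\|z\|\le2\operatorname{dist}(z,B^G)$. Given an almost invariant sequence in $B/B^G$, choose lifts of norm at most $2$ and normalize them. The resulting sequence is almost invariant and violates (4).

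Now assume (T), and let $B$ be as in case 1 or 2. By Lemma 6, the formula $\pi(g)Mx=M\rho(g)x$ defines a continuous orthogonal representation on the closed span of $M(B)$. If $(x_n)$ is almost invariant, so is $(Mx_n)$. Property (T) gives, for large $n$, invariant unit vectors $\xi_n$ with $\|Mx_n-\xi_n\|\to0$.

In case 1, the invariant vectors $M^{-1}\xi_n$ prove (4). In case 2, we have $\sup_{g\in G}\|M\rho(g)x_n-Mx_n\|\to0$, and hence $\sup_{g\in G}\|\rho(g)x_n-x_n\|\to0$. The circumcentres in $B$ of the orbits of the $x_n$ then prove (4).

In case 3, the dual $B^*$ falls under case 2. Since $B$ is uniformly convex and uniformly smooth, the duality map is a uniform homeomorphism between the unit spheres of $B$ and $B^*$ [BL, Appendix A]. It is equivariant, so (4) passes from $B^*$ to $B$.

Finally, suppose that $G$ fails (T). Take an orthogonal representation on a separable Hilbert space $H$ with $H^G=0$ and an almost invariant sequence $(\xi_n)$. After rescaling, the Gaussian construction [BHV, §A.7] embeds $H$ linearly, isometrically and equivariantly in an isometric representation on $L^p[0,1]$. If (4) held there, the diameters of the orbits of the $\xi_n$ would tend to $0$. For large $n$ their circumcentres in $H$ would be nonzero invariant vectors, a contradiction. ∎

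## References

[BBBS] Saar Bader, Shaked Bader, U. Bader, R. Sauer, *Fixed point properties and cohomology of Banach representations of arithmetic groups*, arXiv:2609.24951.

[BFGM] U. Bader, A. Furman, T. Gelander, N. Monod, *Property (T) and rigidity for actions on Banach spaces*, Acta Math. 198 (2007), 57–105.

[BG] K. Boucher, G. Grützner, *Uniformly affine actions on Banach spaces: growth of cocycles*, arXiv:2601.06322.

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge Univ. Press, 2008.

[BL] Y. Benyamini, J. Lindenstrauss, *Geometric Nonlinear Functional Analysis*, Vol. 1, AMS, 2000.

[BW] A. Borel, N. Wallach, *Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups*, 2nd ed., AMS, 2000.

[Ca] P. Cartier, *Representations of p-adic groups: a survey*, Proc. Sympos. Pure Math. 33, Part 1, AMS, 1979.

[Ch] Q. Cheng, *Kazhdan's property (T) for subspaces and quotients of $L_p$-spaces*, arXiv:2609.01447.

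[Da] M. M. Day, *Some more uniformly convex spaces*, Bull. Amer. Math. Soc. 47 (1941).

[dlS] M. de la Salle, *Strong property (T) for higher-rank lattices*, Acta Math. 223 (2019), 151–193.

[Fu] H. Furstenberg, *A Poisson formula for semi-simple Lie groups*, Ann. of Math. 77 (1963).

[He] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.

[KS] N. Korevaar, R. Schoen, *Global existence theorems for harmonic maps to non-locally compact spaces*, Comm. Anal. Geom. 5 (1997).

[La] V. Lafforgue, *Un renforcement de la propriété (T)*, Duke Math. J. 143 (2008); *Propriété (T) renforcée banachique et transformation de Fourier rapide*, J. Topol. Anal. 1 (2009).

[Li] B. Liao, *Strong Banach property (T) for simple algebraic groups of higher rank*, J. Topol. Anal. 6 (2014).

[LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000), 5–53.

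[LP] A. López Neumann, J. Paucar, *On growth of cocycles of isometric representations on $L^p$-spaces*, arXiv:2501.12808.

[LS] T. de Laat, M. de la Salle, *Actions of higher rank groups on uniformly convex Banach spaces*, arXiv:2303.01405.

[Ma] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[Mo] N. Mok, *Harmonic forms with values in locally constant Hilbert bundles*, J. Fourier Anal. Appl., special issue (1995).

[O1] I. Oppenheim, *Banach property (T) for $\mathrm{SL}_n(\mathbb Z)$ and its applications*, Invent. Math. 234 (2023), 893–930.

[O2] I. Oppenheim, *The property (T) threshold for random groups and Banach fixed point properties*, arXiv:2609.21255.

[Oz] N. Ozawa, *A functional analysis proof of Gromov's polynomial growth theorem*, arXiv:1510.04223.

[Ru] W. Rudin, *$L^p$-isometries and equimeasurability*, Indiana Univ. Math. J. 25 (1976).

[Sh] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000), 1–54.
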